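\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\begin{document}

\title{Minimal spheres in long ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of non-congruent embedded minimal two-spheres in a three-dimensional ellipsoid tends to infinity with one of its semi-axes, whatever the other three may be. This was known for ellipsoids of revolution. In general only three non-planar minimal spheres were known.

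The result follows from a local theorem which assumes no symmetry. An embedded minimal sphere whose lowest Jacobi eigenvalue is $-\mu$, with $\mu>0$ small, is accompanied by embedded minimal spheres with $N$ layers for every $N$ up to a constant times $(\mu\log(1/\mu))^{-1/2}$. We prove that spheres with $N$ layers cannot degenerate, so that their signed count is a deformation invariant, and that this count is $2$ modulo $4$.
\end{abstract}

\maketitle

\section{Introduction}

Every minimal two-sphere in the round three-sphere is an equator \cite{Almgren}. The ellipsoid
\[
E(a,b,c,d)=\left\{\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}+\frac{x_3^2}{c^2}+\frac{x_4^2}{d^2}=1\right\}\subset\R^4
\]
likewise contains the four \emph{planar} minimal spheres cut out by the coordinate hyperplanes, and Yau asked whether all minimal spheres in an ellipsoid are planar \cite{Yau}. For embedded spheres in nearly round ellipsoids this is so, by work of White \cite{White91}. Four is also the number of embedded minimal spheres which Wang and Zhou found in every three-sphere of positive Ricci curvature \cite{WZ}.

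Long ellipsoids behave differently. Fix $b,c,d$, let $a\to\infty$, and consider the cross-section $\{x_1=0\}$. Haslhofer and Ketover used min-max theory to find a non-planar embedded minimal sphere which converges to the cross-section with multiplicity two \cite{HK}. Bettiol and Piccione then showed that if two of $b,c,d$ coincide, every multiplicity occurs, and the number of minimal spheres grows at least linearly in $a$ \cite{BP}. Their spheres are surfaces of revolution, found by bifurcation theory for an ordinary differential equation. When $b,c,d$ are distinct there is no such equation. The best result we know of in that case is due to Talipov, who obtained three non-planar spheres \cite{Talipov}. This leaves open whether the number of minimal spheres stays bounded.

We show that it does not, and that every multiplicity occurs.

\begin{theorem}\label{thm:ellipsoid}
Fix $b,c,d>0$, and let $A$ be the area of the cross-section $\{x_1=0\}$. There is $\kappa>0$ such that, for all sufficiently large $a$ and every integer $N$ with
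\[
2\le N\le \frac{\kappa\,a}{\sqrt{\log a}},
\]
the ellipsoid $E(a,b,c,d)$ contains an embedded minimal two-sphere of area $NA+O(a^{-4})$, lying within distance $O(a^{-4})$ of the cross-section. The implied constants do not depend on $N$. These spheres are non-planar and pairwise non-congruent.
\end{theorem}

The only feature of the ellipsoid which we use is that its cross-section is barely unstable. For an embedded minimal sphere $S$ in a three-manifold, with unit normal $\nu$ and second fundamental form $\mathrm{II}$, write $\lambda_1(S)$ for the lowest eigenvalue of the Jacobi operator $-\Delta-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)$.

\begin{theorem}\label{thm:main}
Let $g_k\to g$ be smoothly convergent metrics on a three-manifold. Let $S_k$ be embedded $g_k$-minimal spheres converging smoothly to an embedded sphere $S$, and suppose that
\[
\lambda_1(S_k)=-\mu_k,\qquad \mu_k>0,\qquad \mu_k\to0 .
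\]
There are $\kappa,C>0$, depending only on $(g,S)$, with the following property. For all large $k$ and every integer $N\ge2$ with
\[
N^2\mu_k\log(1/\mu_k)\le\kappa,
\]
there is an embedded $g_k$-minimal sphere $\Sigma$ within distance $C\mu_k^2$ of $S_k$ such that
\[
|\area(\Sigma)-N\area(S_k)|\le C\mu_k^2 .
\]
If $g_k$ is bumpy, there are at least two such spheres.
\end{theorem}

Here a metric is \emph{bumpy} if no closed minimal surface has a non-zero Jacobi field. The theorem applies, for instance, whenever a stable and an unstable minimal sphere merge in a one-parameter family of metrics: the number of embedded minimal spheres tends to infinity as the moment of collision is approached. It also gives:

\begin{corollary}\label{cor:product}
Let $g$ be any product metric on $S^2\times S^1$. For each $m$, there is a $C^\infty$ neighborhood of $g$ in which every bumpy metric has at least $m$ embedded minimal spheres.
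\end{corollary}

These results are proved in Section \ref{sec:main}.

\begin{remark}
For ellipsoids of revolution our lower bound is smaller than that of \cite{BP} by the factor $\sqrt{\log a}$. We do not know whether the growth is linear in general. We also make no claim about spheres with $\lambda_1=0$.
\end{remark}

\begin{remark}
Minimal surfaces made of nearly parallel layers joined by small necks are usually produced by gluing; see Kapouleas and McGrath \cite{KM}, Wiygul \cite{Wiygul}, and Chu and Stern \cite{ChuStern}. Those constructions join adjacent layers by many necks and yield surfaces of large genus. We do no gluing, and never locate the necks. Our main tool is White's degree \cite{White91}. Its evaluation ends in a shooting problem for surfaces of revolution, which is a simplified relative of the problem solved in \cite{BP}.
\end{remark}

\section{Counting spheres with many layers}

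This section describes the argument informally. Nothing in it is used later.

Picture $N$ copies of $S$ at heights $t_1<\dots<t_N$, with consecutive copies joined by one catenoidal neck of radius $\tau_i$. Balancing vertical forces on each layer gives $\tau_i-\tau_{i-1}\sim-\mu t_i$, and the shape of the catenoid gives $t_{i+1}-t_i\sim\tau_i\log(1/\tau_i)$. These relations can be solved with $\log(1/\tau_i)\sim 1/(\mu N^2)$. In the range of Theorem \ref{thm:main}, we therefore expect such a sphere to fit in a slab of width $\mu^2$.

We consider \emph{all} embedded minimal spheres in this slab whose area is within half a layer of $N\area(S)$. As the metric varies, a sphere might leave this set in three ways. It might touch the boundary of the slab, but $N$ layers are too few to climb that high. Its area might drift, but the area is always close to an integer number of layers. Finally, its necks might collapse, but then the limit would be a stable surface, and the slab contains none.

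The signed count of these spheres is thus an invariant, and we may compute it in a rotationally symmetric slab. There only the surfaces of revolution contribute. Reflection symmetries then reduce the count modulo $4$ to the intermediate value theorem.

\section{Slabs}

In this section we fix the class of metrics in which all deformations will take place.

\subsection{Definition and conventions}\label{sec:conventions}
On the two-sphere $S$ fix the reference metric
\[
\gamma_*=dr^2+\rho(r)^2d\vartheta^2,\qquad -2\le r\le2,\quad \vartheta\in\R/2\pi\Z,
\]
where $\rho$ is smooth, even, positive on $(-2,2)$, and equal to $2-|r|$ for $|r|\ge1$. The two caps $\{|r|\ge1\}$ are flat unit disks. On $S\times[-1,1]$, with height coordinate $t$, put $g_0=dt^2+\gamma_*$ and $S_t=S\times\{t\}$.

We consider metrics of class $C^{10}$ and of the form
\[
g=\varphi^2dt^2+\gamma_t ,
\]
where $\varphi$ is a positive function on $S\times[-1,1]$ and $\gamma_t$ is a family of metrics on $S$. Let $dA_t$ be the area form of $\gamma_t$, and define the function $w$ by
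\[
\partial_t\,dA_t=-w\,dA_t .
\]
For $0<\mu<e^{-1}$ we write throughout
\[
\eps=\mu^2,\qquad \ell=\log(1/\mu).
\]

\begin{definition}
Such a metric is a \emph{$(\Lambda,\mu)$-slab} if:
\begin{enumerate}
\item[(S1)] $\Lambda^{-1}g_0\le g\le\Lambda g_0$ and $\|g\|_{C^{10}}\le\Lambda$;
\item[(S2)] $w$ vanishes on $S_0$, and $0\le w/t\le\Lambda\mu$ for $|t|\le\eps$;
\item[(S3)] for each $|t|\le\eps$, the function $w/t$ is not identically zero on $S_t$.
\end{enumerate}
On $S_0$, the quotient $w/t$ means $\partial_tw$. We write $A=\area(S_0)$.
\end{definition}

The sphere $S_0$ is minimal. It is unstable, since the second derivative of $\area(S_t)$ at $t=0$ is $-\int\partial_tw\,dA_0<0$.

From now on, $c$ and $C$ denote positive constants which depend only on $\Lambda$ and may change from line to line. We will study surfaces of area at most $L$, where
\begin{equation}\label{eq:standing}
L\ge1,\qquad \mu L^2\ell\le\kappa ,
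\end{equation}
and $\kappa=\kappa(\Lambda)>0$ is sufficiently small. In particular $\mu\le\kappa$ is small.

\subsection{First variation}
On a surface $\Sigma$ we write $\nabla t$ for the intrinsic gradient of $t|_\Sigma$. If $\sigma$ is the inner product of the unit normal of $\Sigma$ with the vertical unit vector $\varphi^{-1}\partial_t$, then
\[
|\nabla t|^2=\varphi^{-2}(1-\sigma^2).
\]

\begin{lemma}
Let $\Sigma$ be a minimal surface in a slab. Then
\begin{equation}\label{eq:height}
\dv_\Sigma(\varphi^2\nabla t)=-w+O(|\nabla t|^2).
\end{equation}
Suppose moreover that $\Sigma$ is closed and lies in $\{|t|\le\eps\}$. Then for each $C^1$ vector field $Y$ on $S$ and each $C^1$ function $\chi=\chi(t)\ge0$,
\begin{equation}\label{eq:horizontal}
\left|\int_\Sigma\chi\,\dv_{\gamma_0}Y\right|\le C\int_\Sigma\Big(\chi\,(|Y|+|DY|)\,|\nabla t|^2+\eps^2\chi\,|Y|+|\chi'|\,|Y|\,|\nabla t|\Big).
\end{equation}
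\end{lemma}

\begin{proof}
Let $Z$ be $\partial_t$, or $Y$ extended independently of $t$. In both cases the Lie derivative $B=\mathcal L_Zg$ has no mixed horizontal and vertical components. Its trace over $T\Sigma$ therefore differs from its trace over the horizontal plane by $O(|B|(1-\sigma^2))$. This gives
\[
\dv_\Sigma\partial_t=-w+O(|\nabla t|^2),\qquad
\dv_\Sigma Y=\dv_{\gamma_t}Y+O\big((|Y|+|DY|)|\nabla t|^2\big).
\]
The tangential part of $\partial_t$ is $\varphi^2\nabla t$, so the first formula and minimality give \eqref{eq:height}.

Since $w$ vanishes on $S_0$, the function $\log(dA_t/dA_0)$ is $O(t^2)$ in $C^1(S)$. Hence $\dv_{\gamma_t}Y=\dv_{\gamma_0}Y+O(\eps^2|Y|)$. Now \eqref{eq:horizontal} follows from $\int_\Sigma\dv_\Sigma(\chi Y)=0$.
\end{proof}

\section{Height and area}\label{sec:estimates}

Throughout this section, $\Sigma$ is a closed connected embedded minimal surface in the part $\{|t|\le\eps\}$ of a $(\Lambda,\mu)$-slab. We assume that $\area(\Sigma)\le L$ and that \eqref{eq:standing} holds.

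\subsection{Tilt}

\begin{lemma}\label{lem:tilt}
The function $t$ vanishes somewhere on $\Sigma$. For each interval $I$,
\begin{equation}\label{eq:tilt}
\int_{\Sigma\cap\{t\in I\}}|\nabla t|^2\le C\mu\eps L\,|I| .
\end{equation}
In particular $\int_\Sigma|\nabla t|^2\le C\mu\eps^2L$.
\end{lemma}

\begin{proof}
Suppose $t>0$ on $\Sigma$. By \eqref{eq:height} and (S2), $\dv_\Sigma(\varphi^2\nabla t)\le C|\nabla t|^2$. The strong maximum principle shows that $t$ is constant. Then $\Sigma$ is a slice $S_t$ on which $w$ vanishes, contrary to (S3). The case $t<0$ is the same.

Multiply \eqref{eq:height} by $f(t)$, where $f'$ is the characteristic function of $I$ and $|f|\le|I|$. Integration by parts gives
\[
\int_{\Sigma\cap\{t\in I\}}|\nabla t|^2\le C|I|\Big(\mu\eps L+\int_\Sigma|\nabla t|^2\Big).
\]
For $I=[-\eps,\eps]$ the last term can be absorbed on the left, which proves the final assertion. Substituting it back proves \eqref{eq:tilt}.
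\end{proof}

\subsection{Height}
A catenoid of vertical flux $\tau$ spreads out to unit size within a height of order $\tau\log(1/\tau)$. The next lemma says the same of $\Sigma$, without any knowledge of its shape. The proof is a tilt-excess argument in the manner of Allard \cite{Allard}.

\begin{lemma}\label{lem:layer}
There is $K=K(\Lambda)\ge1$ such that, with $\delta=K\mu\eps L\ell$, every $p\in\Sigma$ satisfies
\[
\area\big(\Sigma\cap\{|t-t(p)|<\delta\}\big)\ge c .
\]
\end{lemma}

\begin{proof}
We choose $K$ below, and then take $\kappa\le1/K$, so that $\mu^3\le\delta\le\eps$. Fix a smooth function $\psi\colon\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put
\[
\chi=\psi\big((t-t(p))/\delta\big)^2 .
\]
Then $|\chi'|\le C\delta^{-1}\sqrt\chi$. By \eqref{eq:tilt}, the integral $T$ of $|\nabla t|^2$ over $\Sigma\cap\{|t-t(p)|<\delta\}$ satisfies
\begin{equation}\label{eq:T}
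T\le \frac{C\delta^2}{K\ell}.
\end{equation}

Let $\mathsf d$ be the $\gamma_0$-distance on $S$ to the projection of $p$, and set
\[
\Theta=\sup_{s\ge\delta}\ s^{-2}\int_{\Sigma\cap\{\mathsf d\le s\}}\chi .
\]
The monotonicity formula in a ball of radius $c\delta$ about $p$ gives $\Theta\ge c$, with a constant independent of $K$. Choose $s$, between $\delta$ and the diameter of $S$, at which at least half of this supremum is attained.

Let $\eta=s^{-2}\psi(\mathsf d/2s)$. Its mean value $\bar\eta$ on $(S,\gamma_0)$ is at most $C$. Solve $\Delta_{\gamma_0}f=\eta-\bar\eta$, and let $Y$ be the gradient of $f$. The gradient bound for the Green's function, and Schauder estimates at scale $s$, give
\[
|Y|\le\frac{C}{s+\mathsf d},\qquad |DY|\le\frac{C}{s^2}\le\frac{C}{\delta^2}.
\]
There are at most $C\ell$ dyadic scales between $s$ and the diameter. Summing over them,
\[
\int_\Sigma\chi|Y|\le C\Theta,\qquad \int_\Sigma\chi|Y|^2\le C\Theta\ell .
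\]
We now apply \eqref{eq:horizontal}, the Cauchy--Schwarz inequality, and \eqref{eq:T}:
\begin{align*}
\frac{\Theta}{2}\le\int_\Sigma\chi\eta
&\le C\int_\Sigma\chi+\frac{CT}{\delta^2}+C\eps^2\Theta+\frac{C}{\delta}\sqrt{\Theta\ell T}\\
&\le C\int_\Sigma\chi+\frac{C}{K}+C\eps^2\Theta+C\sqrt{\frac{\Theta}{K}} .
\end{align*}
Since $\Theta\ge c$, the last three terms add up to at most $\Theta/4$ when $K$ is large and $\eps$ is small. Thus $\int_\Sigma\chi\ge c$.
\end{proof}

\begin{proposition}\label{prop:height}
The surface $\Sigma$ lies in $\{|t|\le\eps/2\}$.
\end{proposition}

\begin{proof}
The set $t(\Sigma)$ is an interval containing $0$. By Lemma \ref{lem:layer}, it contains at most $CL$ points at mutual distance at least $2\delta$. Its length is therefore at most
\[
CL\delta=CK\mu L^2\ell\,\eps\le CK\kappa\,\eps .
\]
This is at most $\eps/2$ for small $\kappa$.
\end{proof}

\subsection{Area}

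\begin{proposition}\label{prop:area}
If $\Sigma$ is a sphere, then $|\area(\Sigma)-mA|\le C\eps$ for some integer $m$.
\end{proposition}

\begin{proof}
Fix a smooth even function $\zeta\colon[-1,1]\to[0,1]$ which vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $(-\frac12,\frac12)$. For $x\in S$ put
\[
n(x)=\sum_{p\in\Sigma\cap(\{x\}\times[-1,1])}\zeta(\sigma(p)).
\]
Where $|\sigma|>\frac18$, the projection $\Sigma\to S$ is a local diffeomorphism with bounded distortion. So $n$ is a $C^1$ function. The Jacobian of the projection is $|\sigma|\,dA_0/dA_t$, and Lemma \ref{lem:tilt} gives
\begin{equation}\label{eq:n}
\left|\area(\Sigma)-\int_S n\,dA_0\right|\le C\int_\Sigma\big(|\nabla t|^2+\eps^2\big)\le C\eps^2L\le C\eps .
\end{equation}

Let $\Sigma'=\{|\sigma|\le\frac12\}$. By Lemma \ref{lem:tilt}, $\area(\Sigma')\le C\mu\eps^2L$. Since $\Sigma$ is a sphere, the Gauss equation and the Gauss--Bonnet formula give $\int_\Sigma|\mathrm{II}|^2\le CL$. As $|\nabla\sigma|\le|\mathrm{II}|+C$, we obtain
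\[
\int_S|Dn|\,dA_0\le C\int_{\Sigma'}(|\mathrm{II}|+1)\le C\sqrt{L\cdot\mu\eps^2L}\le C\eps .
\]
By the Poincar\'e inequality, $n$ is within $C\eps$ of its mean value $\bar n$ in $L^1(S)$. On the other hand, $n$ is an integer outside the projection of $\Sigma'$, hence on at least half of $S$. So $\bar n$ is within $C\eps$ of an integer, and the result follows from \eqref{eq:n}.
\end{proof}

\section{Compactness and the degree}

Fix an integer $N\ge2$ with $\mu N^2\ell\le\kappa$. After decreasing $\kappa$, the results of Section \ref{sec:estimates} apply to surfaces of area at most $(N+1)A$, with $L=CN$.

\begin{definition}
For a $(\Lambda,\mu)$-slab $g$, let $\K_N(g)$ be the set of embedded minimal spheres $\Sigma\subset\{|t|\le\eps\}$ with $|\area(\Sigma)-NA|\le A/2$.
\end{definition}

By Propositions \ref{prop:height} and \ref{prop:area}, every $\Sigma\in\K_N(g)$ satisfies the stronger conditions
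\begin{equation}\label{eq:improved}
\Sigma\subset\{|t|\le\eps/2\},\qquad |\area(\Sigma)-NA|\le C\eps\le A/4 .
\end{equation}

\subsection{Necks do not collapse}

\begin{lemma}\label{lem:nostable}
No closed connected embedded minimal surface in $\{|t|\le\eps\}$ of area at most $L$ is stable.
\end{lemma}

\begin{proof}
Suppose $\Sigma$ is such a stable surface. It is two-sided, since the slab is simply connected. Schoen's curvature estimate for stable two-sided surfaces \cite{Schoen} gives $|\mathrm{II}|\le C$. Thus the Hessian of $t|_\Sigma$ is bounded, and $|t|\le\eps$ implies $|\nabla t|\le C\sqrt\eps$. It follows that $\Sigma$ covers $S$, and so is a graph over $S$, with bounded geometry and diameter.

The elliptic gradient estimate on this graph and \eqref{eq:height} give
\[
\sup|\nabla t|\le C\sup|\dv_\Sigma(\varphi^2\nabla t)|\le C\mu\sup|t|+C\sqrt\eps\,\sup|\nabla t| .
\]
Since $t$ vanishes somewhere, $\sup|t|\le C\sup|\nabla t|$. For small $\mu$ we conclude that $t\equiv0$. But $S_0$ is unstable.
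\end{proof}

\begin{proposition}\label{prop:compact}
Let $g_s$, $s\in[0,1]$, be a continuous path of $(\Lambda,\mu)$-slabs. Then the set of pairs $(s,\Sigma)$ with $\Sigma\in\K_N(g_s)$ is compact. It is open in the space of all pairs $(s,\Sigma)$ with $\Sigma$ an embedded $g_s$-minimal sphere.
\end{proposition}

\begin{proof}
Openness follows from \eqref{eq:improved}.

For compactness we use the following theorem \cite{ChoiSchoen, White87}. Consider closed connected embedded surfaces of bounded area and genus in a compact subset of a three-manifold, minimal for a convergent sequence of metrics. A subsequence converges, with some multiplicity, to a closed connected embedded minimal surface. The convergence is graphical away from finitely many points, and is graphical everywhere if the multiplicity is one.

In our situation the limit is two-sided. If the multiplicity exceeds one, the normalized distance between two sheets converges to a positive Jacobi field on the complement of the finite set. That complement is then stable, and a logarithmic cut-off shows that the whole limit is stable. This contradicts Lemma \ref{lem:nostable}. So the multiplicity is one, and the limit is a sphere in $\K_N$.
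\end{proof}

\subsection{White's degree}
We recall the following from \cite[Theorems 2.1 and 5.1]{White91}. The pairs $(g,\Sigma)$, with $g$ a $C^{10}$ metric and $\Sigma$ an embedded $g$-minimal sphere, form a separable Banach manifold. Its projection to the space of metrics is Fredholm of index zero. A pair is a regular point exactly when $\Sigma$ is \emph{nondegenerate}, that is, has no non-zero Jacobi field. If an open set of pairs projects properly to a connected open set of metrics, then the sum of $(-1)^{\ind\Sigma}$ over the fiber is the same for all regular values.

Let $\K$ be a compact and open subset of the set of embedded $g$-minimal spheres. Fredholm maps are locally proper. Hence $\{g\}\times\K$ has arbitrarily small neighborhoods which are proper over a ball about $g$ and meet the fiber over $g$ exactly in $\K$. We write $\deg\K$ for the resulting signed count. It is additive under disjoint unions, vanishes if $\K$ is empty, and is constant along any path of metrics over which the sets $\K$ form a compact and open family. Proposition \ref{prop:compact} thus gives:

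\begin{corollary}\label{cor:invariant}
The integer $\deg\K_N(g)$ is constant along paths of $(\Lambda,\mu)$-slabs. \qed
\end{corollary}

\section{Localization}

We will evaluate the degree for a metric with a circle of isometries. The first lemma is proved by White's argument for finite groups \cite{White17}.

\begin{lemma}\label{lem:bumpy}
Let a compact Lie group $G$ act isometrically on $(S\times[-1,1],g)$. Let $H\subset G$ be a closed normal subgroup of finite index. Let $U$ be either the whole slab or the band $\{|r|<\frac14\}$, and suppose that $U$ is $G$-invariant and $g$ is smooth. For a residual set of $G$-invariant $C^{10}$ functions $v$ vanishing outside $U$, every $H$-invariant embedded $e^{2v}g$-minimal sphere which meets $U$ is nondegenerate.
\end{lemma}

\begin{proof}
There are finitely many groups $G'$ with $H\subset G'\subset G$. Fix one, and consider the space $\mathcal M$ of pairs $(v,\Sigma)$ such that $\Sigma$ is minimal, meets $U$, and has stabilizer exactly $G'$. Such a $\Sigma$ has finitely many images under $G$. By unique continuation, the other images meet $\Sigma$ in a nowhere dense set, and the zero set of a non-zero Jacobi field is nowhere dense as well.

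Let $J$ be a non-zero $G'$-invariant normal Jacobi field. Choose $p\in\Sigma\cap U$ on no other image, with $J(p)\ne0$. Choose $v_0$ supported near $p$ with $\int_\Sigma dv_0(J)>0$. If the support is small enough, the average of $v_0$ over $G$ satisfies the same inequality. The Jacobi operator is self-adjoint, so this shows that the linearized equation in $(v,\Sigma)$ maps onto the $G'$-invariant normal fields. Thus $\mathcal M$ is a separable Banach manifold, whose projection to $v$ is Fredholm of index zero.

By the Sard--Smale theorem, the regular values of this projection are residual. The regular points are covered by countably many graphs $v\mapsto\Sigma(v)$ over open sets of functions. It suffices to show that on each graph the closed set of those $v$ for which $\Sigma(v)$ has a non-zero Jacobi field, invariant or not, has no interior.

Take a smooth $v$ in the domain of the graph. Let $v_1$ be the average over $G$ of $\psi\cdot\operatorname{dist}(\cdot,\Sigma(v))^2$, where $\psi\ge0$ is a small bump function at a point of $\Sigma(v)\cap U$ on no other image. Replacing $v$ by $v+sv_1$ keeps $\Sigma(v)$ minimal. It adds to the Jacobi operator $s$ times a non-negative potential which is positive on an open set. By unique continuation this perturbation is positive definite on the kernel. So $\Sigma(v)$ becomes nondegenerate for small $s>0$.
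\end{proof}

\begin{proposition}\label{prop:localize}
Let $g$ be a smooth metric invariant under the rotations in $\vartheta$. Let $\K$ be a compact, open, rotation invariant set of embedded minimal spheres. If no member of $\K$ is a surface of revolution, then $\deg\K=0$.
\end{proposition}

\begin{proof}
A limit of surfaces invariant under rotations of unbounded order is a surface of revolution. Hence for every large prime $p$, the group $\Z/p$ of rotations acts freely on $\K$, and so on a neighborhood of $\K$. Apply Lemma \ref{lem:bumpy} with $G=\Z/p$, $H$ trivial, and $U$ the whole slab. We obtain a nearby $\Z/p$-invariant metric which is a regular value. The spheres which compute $\deg\K$ for this metric fall into orbits of size $p$, and the index is constant on each orbit. So $\deg\K$ is divisible by all large primes.
\end{proof}

\section{The count in a model slab}

\subsection{The model}
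Fix a smooth even function $\beta(r)$ with values in $[0,1]$, positive for $|r|<1$ and zero for $|r|\ge1$. The metric
\[
g_*=dt^2+e^{-\mu t^2\beta(r)/2}\gamma_*
\]
has $w=\mu\beta t$. It is a $(\Lambda,\mu)$-slab with $\Lambda$ independent of $\mu$. Let $G$ be the group generated by the circle $H$ of rotations and the two reflections
\[
\iota_r\colon r\mapsto-r,\qquad \iota_t\colon t\mapsto-t .
\]
Consider $g=e^{2v}g_*$, where $v$ is $G$-invariant and vanishes outside $U=\{|r|<\frac14\}$. Then $w=\mu\beta t-2\partial_tv$, and $\partial_tv$ is odd in $t$. So $g$ is again a slab, with a slightly larger $\Lambda$, provided $v$ is sufficiently small depending on $\mu$. We call these metrics \emph{models}. In a model, the two solid cylinders $\{|r|\ge1\}$ are Euclidean.

\subsection{Surfaces of revolution}
A surface of revolution is described by its profile curve $(r(s),t(s))$, which we parameterize by arclength. Let $2\pi R$ be the length of the orbit through a point of the curve, and define the \emph{flux}
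\[
P=R\varphi^2t' .
\]
For a minimal surface, \eqref{eq:height} says that $P'=-Rw+\omega P$ with $|\omega|\le C|t'|$. Writing $\Omega$ for a primitive of $\omega$, we have
\begin{equation}\label{eq:flux}
(e^{-\Omega}P)'=-e^{-\Omega}Rw .
\end{equation}

All the curves we consider will satisfy
\begin{equation}\label{eq:smallflux}
|P|\le P_0:=C_0\mu\eps N
\end{equation}
for a suitable constant $C_0\ge1$. Such a curve is made of three kinds of pieces.
\begin{itemize}
\item In $\{|r|\le1\}$ we have $|t'|\le CP_0$. The curve crosses this whole region as a nearly horizontal graph, which we call a \emph{strand}.
\item In a Euclidean cylinder, $P$ is constant and $R=2-|r|$ is the distance to the axis. If $P=0$, the curve is a horizontal segment which ends on the axis.
\item If instead $P\ne0$, the curve is an arc of a catenary $R=|P|\cosh((t-t_0)/|P|)$, which we call a \emph{neck}. Its waist has radius $|P|$, and its endpoints on $\{R=1\}$ differ in height by $2|P|\arccosh(1/|P|)$. This height is an increasing function of $|P|\in(0,P_0]$.
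\end{itemize}
In $\{|t|\le\eps\}$, a strand together with the adjacent segments or half-necks generates a surface of area $A+O(P_0+\eps^2)$. Note that $N(P_0+\eps^2)\le C\eps$.

\begin{lemma}\label{lem:monotone}
Let $g$ be a model and $\Sigma\in\K_N(g)$ a surface of revolution. Its profile curve satisfies \eqref{eq:smallflux} and has $N$ strands. It can be oriented so that $t$ is non-decreasing. It then starts on an axis at negative height, and meets $\{t=0\}$ exactly once, transversely.
\end{lemma}

\begin{proof}
The curve is a simple arc with both ends on the axes $r=\pm2$. Integrating \eqref{eq:height} over a disk bounded by an orbit, and using Lemma \ref{lem:tilt}, gives \eqref{eq:smallflux}. The area of $\Sigma$ then shows that there are exactly $N$ strands. They are disjoint graphs, and so are ordered by height.

We claim that every neck joins adjacent strands. Otherwise an intermediate strand enters the region bounded by the neck and $\{R=1\}$. This region does not meet the axis, so that strand continues as a second neck inside it. The second neck has a larger waist and a smaller height than the first, which is impossible.

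It follows that the curve visits the strands in order. Orient it from the lowest to the highest. Then $P>0$ on all necks, and $P=0$ on the two end segments.

Suppose that $P<0$ somewhere on a strand, and let $I$ be a maximal interval on which this holds. Then $P$ vanishes at both ends of $I$. By \eqref{eq:flux}, $w$ takes both signs on $I$, and hence so does $t$. Since $I$ has bounded length, \eqref{eq:flux} and (S2) give
\[
\sup_I|t|\le C\sup_I|P|\le C\mu\sup_I|t| .
\]
This is absurd for small $\mu$. So $P\ge0$ everywhere and $t$ is non-decreasing.

If the initial height were non-negative, \eqref{eq:flux} would force $P\equiv0$. But there is at least one neck. So the curve starts at negative height. It reaches $t=0$ by Lemma \ref{lem:tilt}. Until then $e^{-\Omega}P$ is non-decreasing and not identically zero, so $P>0$ on arrival.
\end{proof}

\subsection{Shooting}
Fix a model. For $h\in(0,\eps]$, let $\Gamma_h$ be the minimal profile curve which starts as a horizontal segment at $(r,t)=(-2,-h)$. Let $\alpha(s)$ be the continuous argument of the complex number $-r(s)+ir'(s)$, with initial value in $(0,\frac\pi2)$. As long as \eqref{eq:smallflux} holds, this number does not vanish. The angle $\alpha$ takes the value $(j-\frac12)\pi$ exactly at the midpoint of the $j$th strand, and the value $j\pi$ exactly at the waist of the $j$th neck.

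We stop $\Gamma_h$ when it first reaches $t=0$ or $\alpha=N\pi$. Let us check that \eqref{eq:smallflux} holds until then. While $t<0$, the function $e^{-\Omega}P$ is non-decreasing, and it becomes positive on the first strand. So $t$ is non-decreasing, the curve does not return to an axis, and $\Omega$ varies by at most $C\eps$. By \eqref{eq:flux},
\begin{equation}\label{eq:shootflux}
0\le P\le C\mu h\int R\,ds .
\end{equation}
While $P$ is small, each strand or neck contributes at most $C$ to the integral, and there are at most $N$ of each. A continuity argument now gives \eqref{eq:smallflux}, if $C_0$ is large enough.

Write $\Phi(h)$ for the value of $\alpha$ at the stopping point. Both stopping conditions are met transversely. So $\Phi$ is continuous on $(0,\eps]$, and differentiable where $\Phi<N\pi$.

\begin{lemma}\label{lem:ends}
We have $\Phi(h)<\pi$ for all sufficiently small $h$, and $\Phi(\eps)=N\pi$.
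\end{lemma}

\begin{proof}
By \eqref{eq:shootflux}, $t=-h(1+O(\mu))$ on the first strand. By \eqref{eq:flux} and (S3), for small $h$ the flux of the first neck lies between $c_1h$ and $Ch$. Here $c_1>0$ depends on the model, but not on $h$. To reach its waist, this neck must rise by
\[
P\arccosh(1/P)\ge c_1h\log(1/Ch).
\]
This exceeds $h$ when $h$ is small. So the curve stops before the first waist.

For the second assertion, note that $\log(1/P_0)\le3\ell$. The total rise over $N$ strands and necks is at most
\[
CNP_0\log(1/P_0)\le C\mu N^2\ell\,\eps\le C\kappa\,\eps<\eps .
\]
So $\Gamma_\eps$ reaches its $N$th waist before it reaches $t=0$.
\end{proof}

\begin{proposition}\label{prop:count}
$\deg\K_N(g_*)\equiv2\pmod4$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:monotone}, every surface of revolution in $\K_N$ meets $U$. So Lemma \ref{lem:bumpy} provides a model $g=e^{2v}g_*$, with $v$ arbitrarily small, for which all surfaces of revolution in $\K_N(g)$ are nondegenerate. The compactness argument of Proposition \ref{prop:compact} shows that this condition on $v$ is open, so we may take $v$ smooth. By Corollary \ref{cor:invariant}, we may compute with $g$.

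The surfaces of revolution form a closed set of isolated points of $\K_N(g)$, hence a finite set $\mathcal R$. Its complement is compact and open, and has degree zero by Proposition \ref{prop:localize}. Therefore
\[
\deg\K_N(g)=\sum_{\Sigma\in\mathcal R}(-1)^{\ind\Sigma}.
\]

The group $\langle\iota_r,\iota_t\rangle$ of order four acts on $\mathcal R$ and preserves the index. The element $\iota_r$ fixes no member, since it moves the lower end of the profile curve to the other axis. So each orbit has four or two elements, and contributes $\pm4$ or $\pm2$ accordingly. It remains to show that the number of orbits with two elements is odd.

Such an orbit has exactly one member whose lower end is on the axis $r=-2$. Its profile curve extends some $\Gamma_h$, and is invariant under $\iota_t$ or under $\iota_r\iota_t$. This symmetry fixes the unique point of the curve with $t=0$. In the first case the curve is vertical there, so the point is the waist of the middle neck and $N$ is even. In the second case $r=0$ there, so the point is the midpoint of the middle strand and $N$ is odd. In both cases
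\begin{equation}\label{eq:match}
\Phi(h)=N\pi/2 .
\end{equation}

Conversely, suppose \eqref{eq:match} holds. Let $\iota$ be $\iota_t$ if $N$ is even, and $\iota_r\iota_t$ if $N$ is odd. Then $\Gamma_h$ and $\iota\Gamma_h$ have the same position and tangent line at $t=0$, so their union is a minimal profile curve. It is simple, since $t$ is strictly increasing between its horizontal end pieces. It lies in $\{|t|\le h\}$ and has $N$ strands, so it generates a member of $\mathcal R$. Thus the orbits with two elements correspond bijectively to the solutions of \eqref{eq:match}.

We claim that $\Phi'(h)\ne0$ at each solution. If $\Gamma_h$ has data $(r,r')$ at $t=0$, then $\iota\Gamma_h$, oriented upwards, has data $(r,-r')$ for even $N$ and $(-r,r')$ for odd $N$. The equation $\Phi'(h)=0$ says that $\partial_hr'=0$ in the first case and $\partial_hr=0$ in the second. So it would make the data of the two curves agree to first order in $h$. The normal variations of the two halves with respect to $h$ would then fit together to a Jacobi field on the sphere. This field is non-zero at the poles, contradicting nondegeneracy.

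By Lemma \ref{lem:ends}, and since $N\ge2$, the function $\Phi-N\pi/2$ is negative near $h=0$ and positive at $h=\eps$. All its zeros are simple. Hence their number is odd.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Spheres in slabs}

\begin{theorem}\label{thm:slab}
For each $\Lambda$ there are $\kappa,C>0$ with the following property. If $g$ is a $(\Lambda,\mu)$-slab and $N\ge2$ is an integer with $N^2\mu\log(1/\mu)\le\kappa$, then
\[
\deg\K_N(g)\equiv2\pmod4 .
\]
In particular there is an embedded minimal sphere $\Sigma\subset\{|t|\le\mu^2\}$ with $|\area(\Sigma)-NA|\le C\mu^2$. If all such spheres are nondegenerate, there are at least two.
\end{theorem}

\begin{proof}
Write $\gamma_t=e^u\hat\gamma_t$, where $\hat\gamma_t$ has the same area form as $\gamma_*$. Then $w=-\partial_tu$. We join $g$ to $g_*$ as follows. Interpolate $\varphi$ and $u$ linearly. Interpolate $\hat\gamma_t$ linearly, and rescale it pointwise to keep its area form fixed.

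Along this path $w$ is a convex combination of its values at the ends, so (S2) and (S3) persist. Condition (S1) holds with a constant $\Lambda'$ depending only on $\Lambda$. Take $\kappa$ as required for $\Lambda'$. The congruence follows from Corollary \ref{cor:invariant} and Proposition \ref{prop:count}, and the area estimate is \eqref{eq:improved}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varphi_k>0$ be the first Jacobi eigenfunction of $S_k$, normalized so that its maximum is a small constant depending only on $(g,S)$. These functions converge smoothly to a positive first eigenfunction of $S$. Extend $\varphi_k$ to a tubular neighborhood, constantly along normal geodesics. Let $t$ be the signed distance to $S_k$ divided by $\varphi_k$.

Flowing from $S_k$ along $\operatorname{grad}t/|\operatorname{grad}t|^2$ identifies a neighborhood of $S_k$ with $S\times[-1,1]$. In these coordinates $g_k=\varphi^2dt^2+\gamma_t$, with $\varphi=\varphi_k$ at $t=0$. These metrics converge smoothly. So for large $k$ they satisfy (S1) with a constant depending only on $(g,S)$.

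The slice $S_t$ has mean curvature $-w/\varphi$. This vanishes at $t=0$, and its $t$-derivative there is the Jacobi operator applied to $\varphi_k$, namely $-\mu_k\varphi_k$. Hence
\[
w/t=\mu_k\varphi_k^2+O(|t|),
\]
uniformly in $k$. For large $k$ and $|t|\le\mu_k^2$, this lies between two fixed positive multiples of $\mu_k$. So (S2) and (S3) hold, and Theorem \ref{thm:slab} applies.
\end{proof}

\subsection{Ellipsoids and products}

\begin{proof}[Proof of Theorem \ref{thm:ellipsoid}]
The cross-section $S=\{x_1=0\}$ does not depend on $a$. Near it, $E(a,b,c,d)$ converges smoothly to the cylinder $\R\times S$ as $a\to\infty$. The sphere $S$ is fixed by a reflection, and so is totally geodesic. Along $S$, the normal $\nu=\partial_{x_1}$ is a principal direction of $E(a,b,c,d)\subset\R^4$, with principal curvature
\[
a^{-2}\left(\frac{x_2^2}{b^4}+\frac{x_3^2}{c^4}+\frac{x_4^2}{d^4}\right)^{-1/2}.
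\]
The other two principal curvatures are those of $S\subset\R^3$. By the Gauss equation, $\mathrm{Ric}(\nu,\nu)=a^{-2}V$ for a positive function $V$ on $S$ which is independent of $a$. Therefore $\lambda_1(S)=-\mu$ with
\[
a^{-2}\min V\le\mu\le a^{-2}\max V .
\]
Apply Theorem \ref{thm:main} along any sequence $a\to\infty$. Its constants depend only on the limiting cylinder, so we obtain the asserted spheres for all large $a$.

Their areas are distinct, so they are pairwise non-congruent. A hyperplane section contained in a small neighborhood of $S$ is a convex surface, whose area is at most $A+o(1)$. Since $N\ge2$, our spheres are non-planar.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
Let $g_k\to g$ be bumpy. The slices $S^2\times\{t\}$ form a circle of $g$-minimal spheres of index zero, whose only Jacobi fields are the constants. By \cite[Theorem 3.2]{White91}, the $g_k$-minimal spheres smoothly close to a slice correspond to the critical points of a function on this circle, with the same index and nullity.

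Let $S_k$ correspond to a maximum. It is nondegenerate, so it has index one and $\lambda_1(S_k)<0$. After passing to a subsequence, $S_k$ converges smoothly to a slice, so $\lambda_1(S_k)\to0$. By Theorem \ref{thm:main}, the number of embedded $g_k$-minimal spheres tends to infinity along this subsequence. As the sequence $g_k$ was arbitrary, the corollary follows.
\end{proof}

\end{document}
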